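\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{a4}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\RR{{\mathbb R}} \def\CC{{\mathbb C}} \def\ZZ{{\mathbb Z}}
\def\Tr{{\rm Tr}}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1:} {\sl #2}\medskip}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{Multilocal Reconstruction:\\ Partition Functions Determine a Unitary Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unitary two-dimensional conformal field theory with
discrete spectrum is determined up to isomorphism by its partition
functions, as proposed by Friedan and Shenker. The theory may be chiral
or not, and need not be rational. If it has no currents, the partition
functions on three-sheeted covers of the sphere already suffice. The
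reason is that one theory on a cover is several copies of that theory on
the sphere, and with three copies the fields on different sheets can be
moved independently. A strongly finitely generated unitary vertex
operator algebra is determined by its partition function in one finite
genus.
\end{abstract}

\section{Introduction}

The partition function of a conformal field theory on the torus lists the
conformal weights with their multiplicities. This is too little to
identify the theory: the chiral theories of the lattices $E_8\oplus E_8$
and $D_{16}^+$ are different, but their partition functions agree below
genus five \cite{GV}. Friedan and Shenker \cite{FS} proposed that the
partition functions of all genera together contain the complete theory.
The difficulty is that pinching a handle does not produce an individual
field. It produces a sum over a basis of fields, each inserted twice.

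We prove that the partition functions determine every unitary theory with
discrete spectrum and a unique vacuum. For theories without currents we
prove much more. It is enough to know the partition functions on covers
of the sphere of degree at most three, which form a locus of dimension
$2g+1$ in a moduli space of dimension $3g-3$ (for $g\geq5$).

For the result on covers, we take a cue from the multilocal fermionization of Rehren and Tedesco
\cite{RT}. They use the covering $z\mapsto z^n$ to identify one Fermi
field with $n$ Fermi fields, trading the number of fields for a change of
localization. For $n=2$, the stress-energy tensor downstairs becomes the
sum of the stress-energy tensors at the two preimages, plus a bilocal
term. We read an arbitrary theory on a branched cover as $n$ copies on the
sphere. A short cut joining two sheets then becomes a series of local
fields. Its term of weight two is again the sum of two stress-energy
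tensors plus a term bilinear in the sheets, and the latter is absent if
there are no currents. Two such sums with one sheet in common generate the
stress-energy tensor of that sheet alone. This allows us to move the two
ends of a handle independently, and so to reach all Riemann surfaces.
Classical invariant theory then recovers the individual fields.

There are two lines of earlier work.

The first concerns vertex operator algebras (VOAs). Gaberdiel and Volpato
\cite{GV} showed that the partition functions of a meromorphic theory
determine its current algebra. Carpi and Codogni \cite{CC} attach to the
partition functions of a VOA $V$ a subalgebra of $V^{{\rm Aut}(V)}$, and
treat a number of examples. They leave the general case open, see
\cite[Problem 13.12, Conjecture 13.13]{CC}.

The second concerns even unimodular lattices. Codogni and Shepherd-Barron
\cite{CSB} proved that their theta series, restricted to Jacobians of all
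genera, still distinguish them. Shepherd-Barron \cite{SB} showed that
trigonal curves suffice. Hyperelliptic curves do not, by a theorem of Poor
\cite{P} on the two lattices above. Our three-sheet result is an analogue
of \cite{SB}, but does not contain it, because lattice theories have
currents.

Two of our tools are not new. The description of covers by twisted sectors
of tensor powers is developed in \cite{BDM}, and the expansion of a short
cut into local fields in \cite{He,CCT}. The principle that real tensors
are determined, up to orthogonal maps, by their complete contractions goes
back to Weyl \cite{W}, and is used for graph parameters in \cite{Sz,Sch}.

\medskip\noindent
{\bf Remark:} By a ``current'' we mean a field of weight $(1,0)$ or
$(0,1)$. By an ``amplitude'' we mean a coefficient in the sewing expansion
of a partition function. The main results only compare amplitudes, so they
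do not require these expansions to converge.

\section{The starting point}

A {\em theory} is a complex vector space $F$ together with correlation
functions $C_N$, subject to the following standard properties.

\begin{itemize}
\item[(A1)] $F=\bigoplus_\lambda F_\lambda$, where $\lambda=(h,\bar h)$
with $h,\bar h\geq0$ and $h-\bar h\in\ZZ$. The subspaces $F_{\leq E}$ of
weight $h+\bar h\leq E$ are finite-dimensional, and $F_{(0,0)}=\CC\Omega$.
Two commuting Virasoro algebras $L_m,\bar L_m$ act on $F$, with $L_0=h$
and $\bar L_0=\bar h$ on $F_\lambda$. They preserve a graded real form
$F^\RR\ni\Omega$. It carries a positive definite scalar product with
$(\Omega,\Omega)=1$, for which $L_{-m},\bar L_{-m}$ are the transposes of
$L_m,\bar L_m$. We extend $(\cdot,\cdot)$ bilinearly to $F$.

\item[(A2)] $C_N(a_1,\dots,a_N;z_1,\dots,z_N)$ is multilinear in
$a_i\in F$, and real analytic on the connected manifold of $N$ distinct
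points in $\CC$. It is invariant under translations and under permutations
of the pairs $(a_i,z_i)$. One has $C_0=1$, and insertions of $\Omega$ may
be omitted. The derivatives $\partial_{z_i},\partial_{\bar z_i}$ act as
$L_{-1},\bar L_{-1}$ on $a_i$. For $a_i\in F^\RR$, one has
$\overline{C_N(a;z)}=C_N(a;\bar z)$.

\item[(A3)] With $D=(-1)^{L_0-\bar L_0}e^{-L_1-\bar L_1}$, the two-point
function is
$$C_2(Da,b;1,0)=(a,e^{L_1+\bar L_1}b).$$

\item[(A4)] Let $\nu=L_{-2}\Omega$. Then $C_{N+1}(\nu,a;w,z)$ is
holomorphic in $w$, and its Laurent expansion at $z_i$ is
$$\sum_m(w-z_i)^{-m-2}\,C_N(a_1,\dots,L_ma_i,\dots,a_N;z).$$
The antiholomorphic analogue holds for $\bar\nu=\bar L_{-2}\Omega$.

\item[(A5)] $C_{N+M}(a,b;z+R,z')\to C_N(a;z)\,C_M(b;z')$ as $R\to+\infty$.
\end{itemize}

An {\em isomorphism} of theories is a linear bijection that preserves all
these data.

These are the usual properties of a unitary bosonic conformal field theory
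on the plane with discrete spectrum and a unique vacuum. The real form is
the fixed space of the PCT operator. In particular, every simple unitary
VOA $V$ \cite{CKLW} is a theory with $\bar L_m=0$. Here $(\cdot,\cdot)$ is
the invariant bilinear form, and $C_N$ is the rational function with
expansion $(\Omega,Y(a_1,z_1)\cdots Y(a_N,z_N)\Omega)$ \cite{FHL}. Property
(A3) is the invariance of the form. An isomorphism in our sense is then an
isomorphism of unitary VOAs, because $C_2$ and $C_3$ determine the vertex
operators.

We note some immediate consequences. By (A3), $C_2(\cdot,\cdot;1,0)$ is
non-degenerate on $F$ and on each $F_{\leq E}$. By (A1),
$L_{-1}\Omega=\bar L_{-1}\Omega=0$, so that $L_1$ and $\bar L_1$ annihilate
$\nu$, $\bar\nu$ and all currents $j$. Hence
\begin{equation}\label{low}
\begin{gathered}
C_1(\nu)=C_1(\bar\nu)=C_1(j)=0,\\
C_2(\nu,\nu;1,0)=(\nu,\nu),\qquad C_2(j,j';1,0)=-(j,j').
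\end{gathered}
\end{equation}

A surface of genus $g$ is obtained from the sphere by sewing the points
$z_{2i-1}$ and $z_{2i}$ with parameters $q_i$ ($i=1,\dots,g$). The
coefficient of $\prod_i q_i^{h_i}\bar q_i^{\bar h_i}$ in its partition
function is the {\em Schottky amplitude}
\begin{equation}\label{G}
G(\lambda_1,\dots,\lambda_g;z)=\sum_{e_1,\dots,e_g}
C_{2g}(e_1,e_1,\dots,e_g,e_g;z_1,\dots,z_{2g}).
\end{equation}
Here and below, $e_i$ runs over an orthonormal basis of
$F^\RR_{\lambda_i}$. We write $c_\lambda=\sum_e e\otimes e\in
F_\lambda\otimes F_\lambda$ for the corresponding Casimir tensor.

Let us now turn to covers. Take $n$ spheres, labelled $0,\dots,n-1$. Cut
two of them along the segment from $x-2\eps$ to $x+2\eps$, and glue them
crosswise. Near the cut, the new surface is parametrized by
$$z=x+\eps\,(w+w^{-1}),$$
and the two preimages of $z$ are $w$ and $w^{-1}$. Up to M\"obius
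transformations, this is the two-fold covering of \cite{RT}. The surface
is therefore obtained by sewing the points $0$ and $\infty$ of the
$w$-sphere to the point $x$ on the two sheets. The sewing parameter is
$\eps$, and the local coordinate at both $0$ and $\infty$ is
$\eps/(z-x)=w/(1+w^2)$.

By the rule for changing local coordinates \cite{Hu}, the two-point
function of the $w$-sphere in these coordinates is $(S^ta,S^tb)$, where
$S^t$ is the transpose of
\begin{equation}\label{S}
S=\exp\sum_{m\geq1}r_m\big(L_{-2m}+\bar L_{-2m}\big).
\end{equation}
The real numbers $r_m$ are fixed by the condition that
$\exp(\sum_m r_mw^{2m+1}\partial_w)$ takes $w/(1+w^2)$ to $w$. In
particular $r_1=1$. Thus the cut amounts to inserting
$\sum_{\mu=(h,\bar h)}\eps^h\bar\eps^{\bar h}\tau_\mu$ at $x$, where
$\tau_\mu\in F\otimes F$ is the component of total weight $\mu$ of the
formal sum
\begin{equation}\label{tau}
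\tau=(S\otimes S)\sum_\lambda c_\lambda .
\end{equation}
We take \eqref{tau} as the definition of $\tau_\mu$, which is a finite sum.

Let $C_N^{\otimes n}$ be the correlation function of $F^{\otimes n}$, that
is, the product of the correlation functions on the $n$ sheets. For a pair
$p=\{k,l\}$ of sheets, let $\tau^p_\mu\in F^{\otimes n}$ be $\tau_\mu$ in
the factors $k,l$, and $\Omega$ in the others. The {\em covering
amplitudes} with $n$ sheets are
\begin{equation}\label{A}
C_N^{\otimes n}\big(\tau^{p_1}_{\mu_1},\dots,\tau^{p_N}_{\mu_N};
x_1,\dots,x_N\big).
\end{equation}
They are the coefficients of the partition function of the cover with $N$
short cuts. We denote by $\nu^{(k)}$ and $L_m^{(k)}$ the conformal vector
and the Virasoro generators of sheet $k$.

\stm{Proposition 1}{(i) The terms of weight two of a cut are
\begin{equation}\label{two}
\tau_{(2,0)}=\nu\otimes\Omega+\Omega\otimes\nu+c_{(1,0)},\qquad
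\tau_{(0,2)}=\bar\nu\otimes\Omega+\Omega\otimes\bar\nu+c_{(0,1)}.
\end{equation}
(ii) Each $c_\lambda$ is a finite linear combination of vectors
$(X\otimes X')\tau_\mu$, where $X,X'$ are words in the Virasoro generators.
The combination is the same for all theories.\\
(iii) The covering amplitudes with three sheets and pairs $\{0,1\}$,
$\{0,2\}$ determine $\dim F_{(1,0)}$ and $\dim F_{(0,1)}$.}

\pf The tensor $c_\lambda$ has total weight $2\lambda$, and $S$ raises $h$
and $\bar h$ by even integers. So only $\lambda=(0,0)$ and $\lambda=(1,0)$
contribute to $\tau_{(2,0)}$, and likewise for $\tau_{(0,2)}$. This gives
(i).

Next, $c_\lambda$ is the component of total weight $2\lambda$ of
$(S^{-1}\otimes S^{-1})\tau$. Only finitely many terms of the exponentials
contribute to it, which gives (ii).

For (iii), insert $\tau_{(2,0)}$ at the points $1$ and $0$. If both cuts
join the sheets $0,1$, then \eqref{low} gives the amplitude
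$2(\nu,\nu)+\dim F_{(1,0)}$. If one of them joins the sheets $0,2$ instead,
it gives $(\nu,\nu)$. The same argument applies to $\tau_{(0,2)}$.
\epf

Formula \eqref{two} is the counterpart of the embedded stress-energy
tensor in \cite[Cor.~3]{RT}. We shall use it as follows.

\begin{enumerate}
\item The covering amplitudes give access to the stress-energy tensors of
the individual sheets, and hence to all Schottky amplitudes. Three sheets
are enough when the current terms in \eqref{two} vanish. This is the
subject of Sect.~3.
\item The Schottky amplitudes determine the theory. This is shown in
Sect.~4, where the main theorem is stated and its proof is completed.
\item For a strongly finitely generated VOA, a single genus is enough.
This is shown in Sect.~5.
\end{enumerate}

\section{Moving the sheets}

We compare two theories $F$ and $F'$, and mark the data of the second by a
prime. A family of pairs $(u,u')\in F^{\otimes n}\times F'^{\otimes n}$ is
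called {\em matched} if
$$C_N^{\otimes n}(u_1,\dots,u_N;x)=C_N'^{\otimes n}(u_1',\dots,u_N';x)$$
for all $N$, all $x$, and all choices of $N$ members of the family,
repetitions allowed. The linear span of a matched family is matched. When
$u'$ is given by the same formula as $u$, we only name $u$. Thus, equality
of the covering amplitudes means that the $\tau^p_\mu$ are matched.

\subsection{Stress-energy tensors}

For a set $K$ of sheets, put $\nu^K=\sum_{k\in K}\nu^{(k)}$ and
$L^K_m=\sum_{k\in K}L_m^{(k)}$.

\stm{Lemma 1}{Suppose that a matched family contains some vectors $\nu^K$
and $\bar\nu^K$. Then it remains matched if we add the images of its
members under all words in the corresponding generators $L^K_m$ and
$\bar L^K_m$.}

\pf By (A4), applied on each sheet of $K$,
$$C_N^{\otimes n}(L^K_mu,\dots;x,\dots)=\frac1{2\pi i}\oint(w-x)^{m+1}\,
C_{N+1}^{\otimes n}(\nu^K,u,\dots;w,x,\dots)\,dw,$$
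where the contour is a small circle around $x$. The analogous formula
holds for $\bar L_m^K$. Each use of it removes one letter and inserts one
member of the original family. The claim follows by induction on the total
length of the words.
\epf

\stm{Corollary 1}{The family
\begin{equation}\label{fam}
\tau_\mu,\quad\nu^{(0)},\quad\nu^{(1)},\quad\bar\nu^{(0)},\quad\bar\nu^{(1)}
\end{equation}
on two sheets is matched in each of the following cases:\\
(i) $F$ and $F'$ have the same covering amplitudes for all $n$;\\
(ii) $F$ has no currents, and $F$ and $F'$ have the same covering
amplitudes with three sheets and pairs $\{0,1\}$, $\{0,2\}$.}

\pf (i) Consider a correlation function of the vectors \eqref{fam}.
Replace each insertion of $\nu^{(k)}$ by $\tau^{\{k,s\}}_{(2,0)}$, and each
insertion of $\bar\nu^{(k)}$ by $\tau^{\{k,s\}}_{(0,2)}$, using a new sheet
$s$ every time. Each new sheet contributes a one-point function. By
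\eqref{two} and \eqref{low}, only the term with $\Omega$ on sheet $s$
survives. So the value is unchanged, and it is now a covering amplitude.

(ii) By Prop.~1(iii), $F'$ has no currents either. By \eqref{two}, the
matched family of the $\tau^p_\mu$ then contains $\nu^{\{0,1\}}$ and
$\nu^{\{0,2\}}$. By Lemma 1 we may add
$$L_0^{\{0,1\}}\nu^{\{0,2\}}=2\nu^{(0)},$$
and therefore also $\nu^{(1)}=\nu^{\{0,1\}}-\nu^{(0)}$. The same holds for
$\bar\nu$. The vectors $\tau^{\{0,1\}}_\mu$, $\nu^{(k)}$, $\bar\nu^{(k)}$
($k=0,1$) have $\Omega$ on sheet $2$. Their correlation functions are thus
those of \eqref{fam}.
\epf

\subsection{Change of localization}

A cut inserts its two fields at the same point $x$ of two sheets. With the
stress-energy tensors of the individual sheets, this restriction can be
removed.

\stm{Proposition 2}{If the family \eqref{fam} is matched, then $F$ and $F'$
have the same Schottky amplitudes in every genus.}

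\pf By Lemma 1 and Prop.~1(ii), the vectors $(1\otimes X)c_\lambda$ are
matched, where $X$ is any linear combination of words in the Virasoro
generators. Fix $\lambda_i$ and $X_i$ for $i=1,\dots,N$, and put
$$H(x,y)=\sum_{e_1,\dots,e_N}C_N(e_1,\dots,e_N;x)\;
C_N(X_1e_1,\dots,X_Ne_N;y).$$
At $y=x$, this is a correlation function of matched vectors. By (A2), a
derivative with respect to $y_i$ or $\bar y_i$ only replaces $X_i$ by
$L_{-1}X_i$ or $\bar L_{-1}X_i$. Hence $H(x,\cdot)$ and $H'(x,\cdot)$ have
the same Taylor series at $x$. They are real analytic on a connected
manifold, so $H=H'$ for all $x$ and $y$.

Now take $N=2g$ and $\lambda_{2i-1}=\lambda_{2i}$. Let $X_{2i}=1$, and let
$X_{2i-1}=D$. On a given weight space, $D$ is a finite combination of words
that does not depend on the theory. Put $y_{2i-1}=y_{2i}+1$, and send the
$g$ pairs of points to infinity along the real axis, one after the other.
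By (A5) and (A3), the second factor in $H$ tends to
$$\prod_{i=1}^g\big(e_{2i-1},e^{L_1+\bar L_1}e_{2i}\big)
=\prod_{i=1}^g(e_{2i-1},e_{2i}).$$
The last equality holds because the two vectors in each pair have the same
weight. So $H(x,y)$ tends to $G(\lambda_2,\lambda_4,\dots,\lambda_{2g};x)$,
and $G=G'$.
\epf

\section{Invariant theory}

It remains to pass from the sums over bases in \eqref{G} to the individual
fields. We first check that the Virasoro action takes care of itself.

\stm{Lemma 2}{Let $\varphi:F\to F'$ be a graded linear bijection that
preserves all correlation functions. Assume that $L_1'\varphi\nu=0$ and
$\bar L_1'\varphi\bar\nu=0$. Then $\varphi$ maps $\Omega$ to $\Omega'$,
intertwines the Virasoro generators, and preserves $(\cdot,\cdot)$.}

\pf From $C_1(\Omega)=1$ we get $\varphi\Omega=\Omega'$. For $b\in F'$,
consider
$$f(w)=C_3'(\varphi\nu,\nu',b;w,0,1).$$
By (A4) for $F$, transported with $\varphi$, this function is meromorphic
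at $w=0$, and the coefficient of $w^{-2}$ is $2C_2'(\nu',b;0,1)$.

On the other hand, we may apply (A4) for $F'$ to the insertion $\nu'$, and
expand around the point $w$. We have $L_2'\varphi\nu\in\CC\Omega'$ and
$L'_1\varphi\nu=0$, while the higher generators annihilate $\varphi\nu$.
This gives
$$f(w)=\alpha\,w^{-4}+2\,C_2'(\varphi\nu,b;w,1)\,w^{-2}+O(|w|^{-1})$$
with a constant $\alpha$. The remainder is uniform by Cauchy's estimates.
Comparing the two expansions, we find
$C_2'(\varphi\nu-\nu',b;0,1)=0$ for all $b$. Hence $\varphi\nu=\nu'$, and in
the same way $\varphi\bar\nu=\bar\nu'$.

Now (A4) for three-point functions, and the non-degeneracy of $C_2'$, show
that $\varphi$ intertwines all $L_m$ and $\bar L_m$. By (A3) it preserves
the bilinear form.
\epf

Choose finitely many configurations $z^{(1)},\dots,z^{(r)}$, of
$N_1,\dots,N_r$ points. Divide the $N_1+\dots+N_r$ arguments of
$\prod_jC_{N_j}(\,\cdot\,;z^{(j)})$ into $g$ pairs, and assign a weight
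$\lambda_i$ to each pair. Insert $e_i$ into both arguments of the $i$-th
pair, and sum over $e_1,\dots,e_g$. We call the resulting number a
{\em contraction} with $g$ pairs.

By permutation invariance and (A5), every contraction with $g$ pairs is an
iterated limit of a Schottky amplitude of genus $g$. Indeed, one places
translates of the $r$ configurations on one sphere, and moves them far
apart.

We shall use three classical facts \cite{W}. Let $W=\bigoplus W_\lambda$ be
a finite orthogonal sum of finite-dimensional Euclidean spaces. Let
$\mathcal K=\prod O(W_\lambda)$ act on a finite list of real multilinear
forms on $W$.
\begin{itemize}
\item[(I1)] The invariant polynomials are spanned by the complete
contractions of products of these forms, with each pair of arguments summed
over an orthonormal basis of one $W_\lambda$.
\item[(I2)] The invariant polynomials separate the orbits of the compact
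group $\mathcal K$.
\item[(I3)] The algebra of invariant polynomials is finitely generated.
\end{itemize}

\stm{Proposition 3}{Two theories with the same contractions are isomorphic.
In particular, this is the case if they have the same Schottky amplitudes
in every genus.}

\pf For each $\lambda$, embed $F_\lambda^\RR$ and $F'^\RR_\lambda$
isometrically into one finite-dimensional Euclidean space $W_\lambda$. Let
$W=\bigoplus_\lambda W_\lambda$. Extend the correlation functions of each
theory to $W$, by letting them vanish on the orthogonal complement of that
theory. This does not change the contractions.

Consider the real multilinear forms ${\rm Re}\,C_N(\,\cdot\,;z)$ and
${\rm Im}\,C_N(\,\cdot\,;z)$ on $W$. By (A2), they are linear combinations
of $C_N(\,\cdot\,;z)$ and $C_N(\,\cdot\,;\bar z)$. So their complete
contractions agree with those of the primed forms.

Take finitely many of these forms, restricted to finitely many weights. By
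(I1) and (I2), the set of $\varphi\in\prod_\lambda O(W_\lambda)$ that carry
them into their primed counterparts is non-empty. It is also closed. These
sets have the finite intersection property, and the full product group is
compact. Hence there is one graded orthogonal map $\varphi$ of $W$ with
$$C_N'(\varphi a_1,\dots,\varphi a_N;z)=C_N(a_1,\dots,a_N;z)$$
for all $N$, $a_i$ and $z$.

The radical of $C_2(\cdot,\cdot;1,0)$ in $W$ is exactly the orthogonal
complement of $F^\RR$, and likewise for $F'$. Therefore $\varphi$ maps
$F^\RR$ onto $F'^\RR$. We extend it complex linearly. Differentiating the
two-point function, and using its non-degeneracy, we see that $\varphi$
intertwines $L_{-1}$ and $\bar L_{-1}$. Being orthogonal, it also
intertwines their transposes $L_1$ and $\bar L_1$. So Lemma 2 applies, and
$\varphi$ is an isomorphism.
\epf

Cor.~1, Prop.~2 and Prop.~3 together give our main result.

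\stm{Theorem}{Let $F$ and $F'$ be theories, for instance simple unitary
VOAs. Each of the following conditions implies that they are isomorphic.\\
(a) They have the same Schottky amplitudes in every genus.\\
(b) They have the same covering amplitudes for every number of sheets.\\
(c) $F$ has no currents, and they have the same covering amplitudes with
three sheets. Only the pairs $\{0,1\}$ and $\{0,2\}$ are needed.}

Part (a) uses only the present section. The passage to several copies is
what gives (b) and (c).

\stm{Corollary 2}{Let $F$ and $F'$ be theories with the same central
charges, which extend to all Riemann surfaces in the sense of Segal
\cite{Se}. If their partition functions agree on all compact Riemann
surfaces, then $F$ and $F'$ are isomorphic. If $F$ has no currents, it
suffices that they agree on all covers of the sphere of degree at most
three.}

\pf By the sewing axiom, the series with coefficients \eqref{G} and
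\eqref{A} converge for small sewing parameters. Their sums are the
partition functions, up to a non-vanishing anomaly factor that depends only
on the central charges and the geometry. For a disconnected cover, one
takes the product over the components.

A convergent series $\sum\alpha_{h,\bar h}\,q^h\bar q^{\bar h}$ with
discrete values of $h+\bar h$ determines its coefficients. One extracts the
powers of $|q|$ in increasing order, and expands each in a Fourier series
in $\arg q$. Doing so for one sewing parameter after the other, we obtain
condition (a), respectively (c).
\epf

The same arguments exclude linear relations among partition functions, as
was shown for lattices in \cite{CSB}.

\stm{Corollary 3}{The families of Schottky amplitudes of pairwise
non-isomorphic theories are linearly independent. For theories without
currents, the same is true of the families of covering amplitudes with
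three sheets.}

\pf The operations in Sect.~3 and the limits that produce contractions are
linear, and do not depend on the theory. So a linear relation among the
amplitudes gives the same relation among the contractions.

The choices that specify a contraction form a monoid under disjoint union.
Each theory defines a multiplicative function on this monoid, with value
$1$ on the empty choice. By Prop.~3, non-isomorphic theories define
different functions. Distinct multiplicative functions are linearly
independent, by Dedekind's lemma.
\epf

Two sheets do not suffice in general. By \cite{P}, the lattice theories of
$E_8\oplus E_8$ and $D_{16}^+$ have the same partition function on every
hyperelliptic curve. In terms of Sect.~3, two sheets provide only the sum
$\nu^{(0)}+\nu^{(1)}$, even in the absence of currents, and this sum moves
both ends of a handle together.

\section{The chiral case}

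For VOAs, we write $V_m$ for the space of weight $m$, and
$Y(a,z)=\sum_ka_{(k)}z^{-k-1}$. A VOA is strongly finitely generated if,
for some $d$, it is spanned by the {\em monomials}
\begin{equation}\label{mon}
a^1_{(-k_1)}\cdots a^r_{(-k_r)}\Omega\qquad(r\geq0,\ k_i\geq1),
\end{equation}
where the {\em generators} $a^i$ are homogeneous of weight between $1$ and
$d$. We may take them real, and assume $d\geq2$. This class contains all
$C_2$-cofinite simple unitary VOAs \cite{GN}, among them the moonshine
module. Currents are allowed.

\stm{Proposition 4}{Let $V$ be a strongly finitely generated simple unitary
VOA. Then there is a genus $g$ such that every simple unitary VOA $V'$ with
the same Schottky amplitudes in genus $g$ is isomorphic to $V$.}

\pf Giving weight zero to some handles, we see that the amplitudes of genus
$g$ contain those of every lower genus. By (A3), the amplitudes of genus
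one are
$$G(m;1,0)=(-1)^m\sum_{p\geq0}\frac1{p!^2}\,
\Tr_{V_m}\big(L_{-1}^pL_1^p\big).$$
The term $p=0$ of the sum is $\dim V_m$. For $p\geq1$, the trace equals
$\Tr_{V_{m-p}}(L_1^pL_{-1}^p)$. By repeated use of the commutation
relations and cyclicity, it is a universal linear combination of the
$\dim V_k$ with $k<m$. So $g\geq1$ already implies $\dim V_m'=\dim V_m$ for
all $m$.

Put $E=2d$. For $N\leq3$ and arguments of weight at most $E$, the function
$C_N\prod_{i<j}(z_i-z_j)^{2E}$ is a polynomial of degree at most $6E$, in
any VOA. It is thus determined by its values on a fixed finite set of real
configurations. Apply (I1) and (I3) to the finitely many forms on
$V^\RR_{\leq E}$ given by these values. Finitely many contractions generate
the invariants. We choose $g\geq1$ at least as large as the number of pairs
in each of them.

If $V'$ has the same amplitudes in genus $g$, then (I2) gives a graded
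orthogonal map $\varphi:V^\RR_{\leq E}\to V'^\RR_{\leq E}$ that preserves
$C_1$, $C_2$ and $C_3$. In particular $\varphi\Omega=\Omega'$. For small
$z$ we have
$$C_3(a,b,c;z,0,1)=\sum_kz^{-k-1}\,C_2(a_{(k)}b,c;0,1),$$
and $C_2'$ is non-degenerate on $V'_{\leq E}$. It follows that
\begin{equation}\label{hom}
\varphi(a_{(k)}b)=(\varphi a)_{(k)}\varphi b
\qquad\hbox{whenever $a,\,b,\,a_{(k)}b\in V_{\leq E}$.}
\end{equation}
For a monomial $M$ as in \eqref{mon}, let $M'\in V'$ be the same expression
in the $\varphi a^i$. By \eqref{hom}, $M'=\varphi M$ if $M$ has weight at
most $E$.

We claim that corresponding monomials have the same correlation functions,
and argue by induction on the total weight. A correlation function of
monomials is an iterated contour integral of a correlation function of
their generators, whose total weight is not larger. So it suffices to treat
generators $a_1,\dots,a_N$. As a function of $z_1$, their correlation
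function is rational and vanishes at infinity. It is therefore the sum of
its principal parts,
$$\sum_{i=2}^N\sum_{k\geq0}(z_1-z_i)^{-k-1}\,
C_{N-1}\big(a_2,\dots,a_{1(k)}a_i,\dots,a_N;z_2,\dots,z_N\big).$$
Each $a_{1(k)}a_i$ has weight less than $E$, and is a linear combination of
monomials of that weight. By \eqref{hom}, $(\varphi a_1)_{(k)}\varphi a_i$
is the same combination of the primed monomials. The total weight has
decreased, which proves the claim.

If a linear combination of primed monomials vanishes, then the same
combination in $V$ has zero two-point function with all of $V$, and so
vanishes too. Thus $M'\mapsto M$ is a well-defined graded linear map from a
subspace of $V'$ onto $V$. Since $\dim V'_m=\dim V_m$, it is a bijection
from all of $V'$. Its inverse $\psi$ is real, extends $\varphi$, and
preserves all correlation functions.

Finally, $L_{-1}a=a_{(-2)}\Omega$. So \eqref{hom} shows that $\varphi$
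intertwines $L_{-1}$ on $V_{<E}$, and hence its transpose $L_1$ on
$V_{\leq E}$. In particular $L_1'\psi\nu=0$. By Lemma 2, $\psi$ is an
isomorphism.
\epf

\section{Conclusion}

We have shown that the partition functions of a unitary conformal field
theory with discrete spectrum determine its fields and all their
correlation functions. The argument has two parts.

(1) A theory on a branched cover is a tensor power of that theory on the
sphere, and a short cut provides the sum of the stress-energy tensors of
two sheets. Without currents, three sheets are enough to separate these
tensors. The two ends of each handle can then be moved independently, so
that three-sheeted covers carry the information of all surfaces.

(2) Moving groups of points apart produces every contraction of the
correlation functions. Unitarity makes the ambiguity in the choice of bases
a compact group, whose orbits these contractions separate.

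Some questions are not settled here. We do not know whether a fixed number
of sheets suffices for all theories with currents, where the last term in
\eqref{two} is present. We also do not know whether the cyclic covers that
compute R\'enyi entropies suffice, since their cuts join all sheets at
once. Our arguments say nothing about non-unitary theories.

\begin{thebibliography}{99}\small
\bibitem{BDM} K.~Barron, C.~Dong, G.~Mason, Twisted sectors for tensor
product vertex operator algebras associated to permutation groups,arXiv:math/9803118.
\bibitem{CCT} P.~Calabrese, J.~Cardy, E.~Tonni, Entanglement entropy of two
disjoint intervals in conformal field theory II, J.\ Stat.\ Mech.\ (2011)
P01021.
\bibitem{CC} S.~Carpi, G.~Codogni, Vertex operator algebras, partition
functions and Teichm\"uller modular forms, arXiv:2605.26972.
\bibitem{CKLW} S.~Carpi, Y.~Kawahigashi, R.~Longo, M.~Weiner, From vertex
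operator algebras to conformal nets and back, Mem.\ Amer.\ Math.\ Soc.\
{\bf 254} (2018).
\bibitem{CSB} G.~Codogni, N.~I.~Shepherd-Barron, The non-existence of
stable Schottky forms, Compos.\ Math.\ {\bf 150} (2014) 679--690.
\bibitem{FHL} I.~Frenkel, Y.-Z.~Huang, J.~Lepowsky, On axiomatic approaches
to vertex operator algebras and modules, Mem.\ Amer.\ Math.\ Soc.\
{\bf 104} (1993).
\bibitem{FS} D.~Friedan, S.~Shenker, The analytic geometry of
two-dimensional conformal field theory, Nucl.\ Phys.\ B {\bf 281} (1987)
509--545.
\bibitem{GN} M.~R.~Gaberdiel, A.~Neitzke, Rationality, quasirationality and
finite W-algebras, arXiv:hep-th/0009235.
\bibitem{GV} M.~R.~Gaberdiel, R.~Volpato, Higher genus partition functions
of meromorphic conformal field theories, JHEP {\bf 06} (2009) 048.
\bibitem{He} M.~Headrick, Entanglement R\'enyi entropies in holographic
theories, Phys.\ Rev.\ D {\bf 82} (2010) 126010.
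\bibitem{Hu} Y.-Z.~Huang, {\em Two-Dimensional Conformal Geometry and
Vertex Operator Algebras}, Birkh\"auser, 1997.
\bibitem{P} C.~Poor, Schottky's form and the hyperelliptic locus, Proc.\
Amer.\ Math.\ Soc.\ {\bf 124} (1996) 1987--1991.
\bibitem{RT} K.-H.~Rehren, G.~Tedesco, Multilocal fermionization, Lett.\
Math.\ Phys.\ {\bf 103} (2013) 19--36.
\bibitem{Sch} A.~Schrijver, Tensor subalgebras and first fundamental
theorems in invariant theory, J.\ Algebra {\bf 319} (2008) 1305--1319.
\bibitem{Se} G.~Segal, The definition of conformal field theory, in:
{\em Topology, Geometry and Quantum Field Theory}, Cambridge University
Press, 2004.
\bibitem{SB} N.~I.~Shepherd-Barron, Siegel modular forms and the gonality
of curves, preprint, 2013.
\bibitem{Sz} B.~Szegedy, Edge coloring models and reflection positivity,
J.\ Amer.\ Math.\ Soc.\ {\bf 20} (2007) 969--988.
\bibitem{W} H.~Weyl, {\em The Classical Groups}, Princeton University
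Press, 1939.
\end{thebibliography}

\end{document}
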